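\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cL{{\mathcal L}}
\def\cA{{\mathcal A}}
\def\eps{\varepsilon}
\def\so{{\mathsf o}}
\def\div{\operatorname{div}}
\def\supp{\operatorname{supp}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Small-time global exact controllability to trajectories\\ for the $2$ and $3$-d compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the barotropic compressible Navier-Stokes equations in dimension $2$ or $3$, controlled on the whole boundary, can be steered from any $H^2$ state with positive density to any smooth trajectory with positive density, in any positive time. No smallness and no geometric condition is required, and the target may be at rest. The proof carries the action of the controls into the fluid by a lattice of small bubbles of near vacuum, which are driven from the boundary through a Runge approximation. A Carleman estimate then yields the exact final state.
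\end{abstract}

\section{Introduction}

Let $\Omega$ be a smooth bounded domain of $\R^d$, $d\in\{2,3\}$. We study the system
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_t\rho+\div(\rho u)=0&\text{ in }(0,T)\times\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)-\cL u+\nabla p(\rho)=0&\text{ in }(0,T)\times\Omega,
\end{array}\right.
\qquad \cL=\mu\Delta+(\lambda+\mu)\nabla\div,
\end{equation}
for the density $\rho$ and the velocity $u$. The viscosities are constant, with $\mu>0$ and $\nu:=\lambda+2\mu>0$. The pressure law belongs to $C^1([0,\infty))\cap C^\infty((0,\infty))$ and is normalized by $p(0)=0$. This includes $p(\rho)=\kappa\rho^\gamma$ for all $\gamma\ge1$.

The controls are the velocity on $\partial\Omega$ and the density on the inflow boundary. As in \cite{EGG}, we look for a solution of \eqref{NS} without boundary conditions, and the controls are its traces. By a \emph{strong solution} we mean one such that $\min\rho>0$ and
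\begin{equation}\label{Reg}
(\rho,u)\in C([0,T];H^2(\Omega))\times\big(L^2(0,T;H^3(\Omega))\cap C([0,T];H^2(\Omega))\big).
\end{equation}

\begin{theorem}\label{Thm-Main}
Let $d\in\{2,3\}$ and $T>0$. Let $(\overline\rho,\overline u)\in C^\infty([0,T]\times\overline\Omega)$ be a solution of \eqref{NS} with $\overline\rho>0$. For every $(\rho_0,u_0)\in H^2(\Omega)\times H^2(\Omega)$ with $\min_{\overline\Omega}\rho_0>0$, there is a strong solution $(\rho,u)$ of \eqref{NS} such that
$$
(\rho,u)(0)=(\rho_0,u_0)\quad\text{ and }\quad(\rho,u)(T)=(\overline\rho,\overline u)(T)\quad\text{ in }\Omega.
$$
\end{theorem}

Ervedoza, Glass and Guerrero \cite{EGG} obtained this conclusion, in the same spaces, under four assumptions: the target is constant, its velocity is not zero, $|\overline u|T$ exceeds the thickness of $\Omega$ in the direction of $\overline u$, and the initial state is close to the target. Theorem \ref{Thm-Main} removes all four. In particular it answers the question on non-constant targets raised in \cite[Section 6]{EGG}, without the condition on the flow of $\overline u$ expected there.

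The earlier exact controllability results that we know of are local. The one-dimensional case was treated in \cite{EGGP} for constant targets, and in \cite{ES} for smooth targets whose flow flushes the domain. The theorem of \cite{EGG} was extended to non-isentropic fluids in \cite{Molina} and to magnetohydrodynamics in \cite{Tao}, under the same kind of assumptions. The restrictions on the velocity and on the time are necessary for the linearized equations, see \cite{Maity,BKL}. Theorem \ref{Thm-Main} is thus a nonlinear phenomenon, in the spirit of Coron's return method \cite{Coron}. For incompressible viscous fluids, small-time global results are given in \cite{CMS} and in the recent preprints \cite{HLZ,LLWZ}. In that setting the pressure transmits the action of the controls instantly, and one can flush the domain with potential flows. This is not available for \eqref{NS}.

We use instead that the momentum equation becomes elliptic in vacuum. Several of our tools are borrowed. Runge approximation was used to move fluid particles by Glass and Horsin \cite{GH}. The fact that many small inclusions produce a volume force is classical in homogenization \cite{Allaire}. Densities glued from a forward and a backward part appear in \cite{EGGP,EGG}, and the Carleman estimate is of the type of \cite{FI}. Our a priori bounds rely on the effective viscous flux \cite{Hoff,Lions}, on the pointwise density estimate of Desjardins \cite{Desjardins}, on Hoff's estimate of the material derivative \cite{Hoff}, on a logarithmic argument as in \cite{SWZ}, and on time-weighted estimates for rough densities as in \cite{PZZ}.

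\smallskip
\noindent{\it Outline.} Section \ref{Sec-Strategy} describes the method. Section \ref{Sec-Final} constructs solutions which end exactly on the target. Section \ref{Sec-Fields} builds the bubbles and the Runge corrector, and Section \ref{Sec-Linear} gives linear estimates which are uniform near vacuum. Theorem \ref{Thm-Main} is proved in Section \ref{Sec-Proof}. Section \ref{Sec-Further} shows that it fails if a part of the boundary is a no-slip wall.

\section{General strategy}\label{Sec-Strategy}

\subsection{Main steps of the proof}

We split $[0,T]$ at a small time $T_1$. On $[T_1,T]$ we construct solutions reaching the target. At time $T_1$ they can absorb any small error on the velocity, but their density $\rho_1$ is imposed.

On $[0,T_1]$ we replace all the fluid. Fix $L\ge1$ with $\overline\Omega\subset B(0,L)$, let $b=20Le_1$, and let $a(t)$ be a smooth path in the segment $[0,b]$ with $a=0$ for $t\le T_1/3$ and $a=b$ for $t\ge2T_1/3$. If $(\rho,u)$ solves
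\begin{equation}\label{NS-moving}
\partial_t\rho+\div(\rho u)=0,\qquad\rho(\partial_tu+u\cdot\nabla u)-\cL u+\nabla p(\rho)=\rho\ddot a\qquad\text{ in }(0,T_1)\times B(0,50L),
\end{equation}
then
\begin{equation}\label{Frame}
(t,x)\mapsto\big(\rho(t,x+a(t)),\ u(t,x+a(t))-\dot a(t)\big)
\end{equation}
solves \eqref{NS}. Our density consists of two lumps and a very small positive background. The first lump is centered at $0$ and is transported forward from $\rho_0$. The second is centered at $b$ and is transported backward from $\rho_1$. We want them to remain almost still in spite of the large force $\rho\ddot a$, and we write
$$
u=w+U+Z.
$$
The explicit field $U$ consists of small sources and sinks which travel through the lumps and keep the mass away from their cores. Forces located in the cores compensate $\rho\ddot a$ on average. Such forces are not allowed. However, they act in the complement of the lumps, which is connected. A field $Z$ supported in this complement therefore cancels them up to a small error. This field is huge, but it only moves the background, whose size is chosen last. The remainder $w$ stays of moderate size. All the unknowns on $[0,T]$ are found together by a Leray-Schauder argument.

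\subsection{Setting and notations}

We work on the torus $\T$ obtained from $[-100L,100L]^d$. We set $B_k=B(0,kL)$ and fix $\theta_k\in C_c^\infty(B_{k+1};[0,1])$ equal to $1$ on $B_k$. We write $f^b=f(\cdot-b)$, $B_k^b=B_k+b$ and $D_u=\partial_t+u\cdot\nabla$. The data are extended to $\rho_0,u_0\in H^2(\T)$ with $\rho_0>0$. The target is extended smoothly to $[-1,T]\times\T$, with $\overline\rho>0$ and $\overline u$ supported in $B_3$.

Let $\zeta\ge0$ be a smooth non-zero function vanishing on $B_{60}$, and let $\cA=-\cL+\zeta$. This operator is coercive on $H^1(\T)$ and is an isomorphism from $W^{k+2,m}(\T)$ to $W^{k,m}(\T)$ for $k\in\mathbb Z$, $1<m<\infty$. The mean of $f$ is $\langle f\rangle$, and $\Delta^{-1}$ acts on $f-\langle f\rangle$. We fix
$$
\alpha=1+d/5,\qquad q=10/3,\qquad\text{ so that }H^\alpha\subset W^{1,q}\subset C^{0,1/10}.
$$
We write $L^2(H^1)$, $L^\infty(L^2)$, etc., when the time interval is clear.

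\section{The controllability problem near the target}\label{Sec-Final}

\subsection{Results}

We state the result as a fixed point problem, since it will be coupled with the one on $[0,T_1]$.

\begin{proposition}\label{Prop-Final}
There are $\eta>0$ and $C_0>0$ with the following property. For each $T_1\in(0,T/4)$ there exist a compact convex subset $\mathscr Y\ni0$ of a Hilbert space, a map $\mathbf y\mapsto(\rho_1,u_1)$ continuous from $\mathscr Y$ to $H^2(\T)\times H^2(\T)$ with its weak topology, and a continuous map
$$
\mathscr H:\mathscr Y\times\{y_0:\ \norm{y_0}_{H^\alpha(\T)}\le\eta^2\}\to\mathscr Y,
$$
such that:
\begin{enumerate}
\item $\norm{\rho_1}_{H^2}+\norm{u_1}_{H^2}\le C_0$ and $\rho_1\ge1/C_0$;
\item if $\mathbf y=\mathscr H(\mathbf y,y_0)$ and $y_0\in H^2$, there is a strong solution of \eqref{NS} on $[T_1,T]\times\Omega$ going from $(\rho_1,u_1+y_0)$ to $(\overline\rho,\overline u)(T)$.
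\end{enumerate}
\end{proposition}

Let $I=(T_1,T)$ and $P=\overline\rho\partial_t-\cL$. For large parameters $\Lambda$ and $s$, and $x\in B_4$, set
$$
\Phi=\frac{se^{5\Lambda L}}{T-t},\qquad\varphi=\Phi-\frac{se^{\Lambda x_1}}{T-t},\qquad\tau=|\nabla\varphi|,\qquad
\norm f_{m,k}=\sum_{j\le k}\norm{\tau^{m-j}e^\varphi\nabla^jf}_{L^2(I\times B_4)}.
$$
For $\Lambda$ large and $s\ge s_0(\Lambda)$ we have $3\Phi/4\le\varphi\le\Phi$, $\tau\ge\Lambda$ and $|\partial_t\varphi|\le\tau^2$. In this section $C$ is independent of $s$ and $\Lambda$, whereas $C_*$ may depend on them. Neither depends on $T_1$ or $\eta$.

\begin{lemma}\label{Lem-Inverse}
For $\Lambda$ large and $s\ge s_0(\Lambda)$, there is a linear operator $\mathcal G$ such that $y=\mathcal Gf$ is supported in $\overline I\times B_3$, solves $Py=f$ in $I\times B_2$, and satisfies
$$
\norm y_Y:=\norm y_{1,3}+\norm{\partial_ty}_{-1,1}\le C\Lambda^{-1}\norm f_{0,1}.
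$$
\end{lemma}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{Lem-Inverse}]
Let $\mathfrak b$ be $\overline\rho/\mu$ or $\overline\rho/\nu$, and let $|m|\le2$. For $z\in C_c^\infty((-1,T)\times B_4)$ we have the Carleman estimate
\begin{equation}\label{Carleman}
\Lambda^{1/2}\norm{\tau^{-m}e^{-\varphi}z}_{L^2}\le C\norm{\tau^{-m-3/2}e^{-\varphi}(\partial_t(\mathfrak bz)+\Delta z)}_{L^2},
\end{equation}
see Appendix \ref{App}. Extend $f$ by zero for $t<T_1$. By duality, there is a solution of $\mathfrak b\partial_ty-\Delta y=f$ in $(-1,T)\times B_4$, linear in $f$, with $\norm{\tau^{m+3/2}e^\varphi y}_{L^2}\le C\Lambda^{-1/2}\norm f_{m,0}$.

On a parabolic cylinder of radius $1/\tau$, both $\tau$ and $e^\varphi$ vary by bounded factors. Interior regularity bounds $\sum_{j\le k+2}\tau^{-j}\norm{\nabla^jy}_{L^2}$ on such a cylinder by $C\norm y_{L^2}+C\sum_{j\le k}\tau^{-2-j}\norm{\nabla^jf}_{L^2}$ on the doubled one. We sum over a covering of $I\times B_3$ with bounded overlap, and multiply $y$ by $\theta_2$. This gives a solution in $I\times B_2$ such that, for $k\le2$,
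\begin{equation}\label{Scalar}
\norm y_{m+3/2,k+2}+\norm{\partial_ty}_{m-1/2,k}\le C\Lambda^{-1/2}\norm f_{m,k}.
\end{equation}
Now solve in this way
$$
\overline\rho\partial_ty_1-\mu\Delta y_1=f,\qquad\overline\rho\partial_t\pi-\nu\Delta\pi=(\lambda+\mu)\div y_1,
$$
with $(m,k)=(0,1)$ and $(m,k)=(1/2,2)$ respectively. Then $P(y_1+\nabla\pi)=f-\partial_t\pi\,\nabla\overline\rho$ in $I\times B_2$. By \eqref{Scalar} and $\tau\ge\Lambda$,
$$
\norm{y_1+\nabla\pi}_Y+\norm{\partial_t\pi\,\nabla\overline\rho}_{0,1}\le C\Lambda^{-1}\norm f_{0,1}.
$$
For $\Lambda$ large, a Neumann series removes the error term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-Final}]
\emph{The map $\mathscr H$.} For $\rho=\overline\rho e^\sigma$ and $u=\overline u+y$, system \eqref{NS} reads
\begin{equation}\label{Perturb}
D_{\overline u+y}\sigma=-\overline\rho^{\,-1}\div(\overline\rho y),\qquad Py=N_1+N_2,
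\end{equation}
where $N_2=(e^{-\sigma}-1)\cL y$ and
$$
N_1=-\overline\rho(\overline u\cdot\nabla y+y\cdot\nabla\overline u+y\cdot\nabla y)+(e^{-\sigma}-1)\cL\overline u-e^{-\sigma}\nabla p(\overline\rho e^\sigma)+\nabla p(\overline\rho).
$$
Let $\vartheta(t)=(t-T_1)^{1-\alpha/2}$. We use maximal regularity with power weights \cite{PS}, which extends to $P$ by freezing $\overline\rho$ in time. It states that, on $I\times\T$,
\begin{equation}\label{MaxReg}
\norm y_{Y'}:=\norm{\vartheta y}_{L^2(H^3)}+\norm{\vartheta\partial_ty}_{L^2(H^1)}+\norm y_{L^\infty(H^\alpha)}\le C\norm{y(T_1)}_{H^\alpha}+C\norm{\vartheta Py}_{L^2(H^1)}.
\end{equation}
The same holds with $(\vartheta,\alpha)$ replaced by $(1,2)$. Since $1/\vartheta\in L^2(I)$, the norm of $Y'$ controls that of $L^1(H^3)$, and by interpolation that of $L^2(H^2)$.

Let $\mathscr Y$ be the set of pairs $\mathbf y=(y^f,y^c)$ with $\norm{y^f}_{Y'}\le\eta^{3/2}$, $\norm{y^c}_Y\le\eta$, and $y^c=0$ outside $B_3$. It is convex, and compact in $L^2(L^2)$. Take a smooth $\chi(t)$ equal to $1$ for $t\le T/3$ and to $0$ for $t\ge T/2$. Given $\mathbf y$, set $y=\chi\theta_2y^f+y^c$, and solve the first equation of \eqref{Perturb} on $I\times\T$ with $\sigma(T)=0$. Note that $\sigma=0$ outside $B_3$. We set
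$$
\rho_1=(\overline\rho e^\sigma)(T_1),\qquad u_1=(\overline u+y^c)(T_1),
$$
and define $\mathscr H(\mathbf y,y_0)=(\tilde y^f,\tilde y^c)$ by
$$
P\tilde y^f=N_2\text{ in }I\times\T,\quad\tilde y^f(T_1)=y_0,\qquad\tilde y^c=\mathcal G\big(N_1+(1-\chi)N_2-\overline\rho\chi'y^f\big).
$$

\emph{Estimates.} The function $e^{2\Phi/3}y$ is bounded by $C_*\eta$ in $L^\infty(H^\alpha)\cap L^2(H^2)\cap L^1(H^3)$, and so is $\vartheta e^{2\Phi/3}y$ in $L^2(H^3)$. We take $C_*\eta\le1$. The usual transport estimate gives
\begin{equation}\label{Sigma}
\norm{\sigma(t)}_{H^2}\le C\int_t^T\norm y_{H^3}\le C_*\eta e^{-2\Phi(t)/3}.
\end{equation}
This proves item 1, as well as $\norm{\vartheta N_2}_{L^2(H^1)}+\norm{(1-\chi)N_2}_{0,1}\le C_*\eta^2$.

For $N_1$ we need a sharper bound. We have $\partial_t\varphi\ge\tau(e^{\Lambda L}-1)/(\Lambda T)$. Hence, for $\Lambda$ and $s$ large and $|m|\le2$, the weight $\varpi=\tau^{m+1/2}e^\varphi$ satisfies $D_{\overline u+y}\log\varpi\ge\tau$. Suppose that $D_{\overline u+y}\psi=\mathsf M\psi+f$ with $\psi(T)=0$, $\norm{\mathsf M}_{L^1(L^\infty)}\le C$, and $f=0$ outside $B_3$. Along each characteristic,
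$$
|\varpi\psi|(t)\le C\int_t^Te^{-\int_t^{t'}\tau}|\varpi f|(t')\,dt'.
$$
Young's inequality in the variable $\int\tau\,dt$ then yields $\norm\psi_{m+1,0}\le C\norm f_{m,0}$.

Split $\sigma=\sigma^f+\sigma^c$ according to the two parts of $y$ in the source term. As in \eqref{Sigma}, $\norm{\sigma^f}_{1,2}\le C_*\eta^{3/2}$, because $\sigma^f=0$ for $t\ge T/2$. We apply the above bound to $\nabla^j\sigma^c$ with $m=-j$, for $j=0,1,2$. The only source term that it does not cover is $\nabla^2y\,\nabla\sigma^c$. Its contribution to $\norm{\nabla^2\sigma^c(t)}_{L^2}$ is at most $C\int_t^T\norm y_{H^3}\norm{\sigma^c}_{H^2}\le C_*\eta^2e^{-4\Phi(t)/3}$. Thus $\norm{\sigma^c}_{1,2}\le C\norm{y^c}_{1,3}+C_*\eta^2$. Using $\norm{\nabla f}_{L^4}^2\le C\norm f_{L^\infty}\norm f_{H^2}$, we get
$$
\norm{N_1}_{0,1}\le C\big(\norm y_{1,2}+\norm\sigma_{1,2}+\norm{\,|\nabla y|^2+|\nabla\sigma|^2}_{0,0}\big)\le C\eta+C_*\eta^{3/2}.
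$$
Therefore $\norm{\tilde y^f}_{Y'}\le C_*\eta^2$ and $\norm{\tilde y^c}_Y\le C\Lambda^{-1}\eta+C_*\eta^{3/2}$. We fix $\Lambda$, then $s$, then $\eta$, so that $\mathscr H$ takes its values in $\mathscr Y$.

\emph{Conclusion.} Along a convergent sequence of $\mathscr Y$, the functions $y$ converge in $C(H^1)$, and the functions $\sigma$ converge uniformly and, at each time, weakly in $H^2$. So $N_1$ and $N_2$ converge weakly in the spaces where they are bounded. The continuity statements follow from the compactness of $\mathscr Y$.

At a fixed point, \eqref{Perturb} holds in $I\times\Omega$, with $(\sigma,y)(T)=0$ and $(\overline u+y)(T_1)=u_1+y_0$ in $\Omega$. Finally let $y_0\in H^2$. For fixed $\sigma$ and small $\eta$, the equation $Py^f=(e^{-\sigma}-1)\cL(\chi\theta_2y^f+y^c)$ is solved by contraction in both versions of \eqref{MaxReg}. Hence $y\in L^2(H^3)\cap H^1(H^1)$, and the solution is strong.
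\end{proof}

\section{Construction of the auxiliary velocity fields}\label{Sec-Fields}

From now on the time interval is $[0,T_1]$, with $T_1\le1$. Let $\mathscr G$ be a set of vector fields supported in $[T_1/3,2T_1/3]\times(B_5\cup B_5^b)$, bounded in every $C^k$ and closed in $C^4$. In this section, constants may depend on $T_1$ and $\mathscr G$. The parameter $h$ is small, and $o(1)$ refers to $h\to0$, uniformly in all the other variables. We set
$$
c=\frac{30L}{T_1},\qquad\ell=\log\frac1h,\qquad\eps=h^{\frac{d+1}{d-1}}\ell^5,\qquad\beta=h\ell^{-3},
$$
so that
\begin{equation}\label{Scales}
h^{d+1}\le\eps^{d-1}\le h^{d+1}\ell^{10},\qquad h^d\eps^{2-d}\le\beta\ell^{-2},\qquad\eps\le h^2\ell^5.
\end{equation}

\subsection{The field $U$}

For each $n\in h\mathbb Z^d$ with $-26L\le n_2\le-4L$ and $|n_i|\le6L$ for $i\ne2$, we put a \emph{source} at $n+cte_2$ and a \emph{sink} at $b+n+c(T_1-t)e_2$. We list all these centers as $x_k(t)$, and denote by $Q_k(t)$ the cube of side $h$ centered at $x_k(t)$. For $t\in[T_1/3,2T_1/3]$, these cubes cover $B_5\cup B_5^b$.

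Let $N$ and $E$ be the usual fundamental solutions of $-\Delta$ and $-\cL$ in $\R^d$. Recall that $\nabla E$ is homogeneous of degree $1-d$ and that $\div(Ee_2)=\nu^{-1}\partial_2N$. Choose smooth fields $S_0,S_1$ such that
$$
S_0(\xi)=\xi/|\xi|^d,\qquad S_1(\xi)=\partial_2E(\xi)e_2\qquad\text{ for }|\xi|\ge1/4.
$$
In this region $\cL S_0=\cL S_1=0$ and $\div S_0=0$. Moreover $\div S_1(e_2)=\nu^{-1}\partial_2^2N(e_2)>0$. Let $m_\eps=\eps^{-d}m_1(\cdot/\eps)$ be a mollifier supported in $B(0,\eps/4)$. For $g\in\mathscr G$, set $g_k(t)=\int_{Q_k(t)}g$ and
\begin{equation}\label{Def-U}
U=\theta_{50}\Big[\sum_k\pm(cS_0+\beta S_1)\Big(\frac{x-x_k}\eps\Big)+U_g\Big],\qquad U_g=\sum_kE*\big(g1_{Q_k}-g_km_\eps(\cdot-x_k)\big),
\end{equation}
with $+$ for sources and $-$ for sinks. The field $U$ is smooth, and
\begin{equation}\label{Eq-U}
-\cL U=g+f_U\ \text{ in }B_{50},\qquad\supp f_U(t)\subset\bigcup_k\overline B(x_k(t),\eps/4).
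\end{equation}
The profile $S_0$ keeps the mass away from the cores. The profile $S_1$ prevents the compression of the particles which stay at the stagnation point of a bubble. We introduce
$$
r(t,x)=\min\big(h,\ \eps+\min_k|x-x_k(t)|\big),\qquad\omega=\ell\eps^{d-1}r^{-d},\qquad\Gamma(x)=|x|^{1-d}\log(10^3L/|x|).
$$

\begin{lemma}\label{Lem-U}
For $h$ small, the following holds at all times.
\begin{enumerate}
\item $U=\pm cS_0((x-x_k)/\eps)+o(1)$, where $x_k$ is the nearest center. Moreover $|\nabla U_g|\le C\beta/(\ell r)$ and $|\partial_tU|+|\nabla U|\le C\omega$.
\item $\norm U_{L^6}+\norm\omega_{L^1}=o(1)$, $\norm\omega_{L^2}\le\ell^4h^{-1/(d-1)}$, and $\Gamma*\omega\le\ell^{14}(\eps/r+h)$. If $|f|\le\omega$, then $\norm f_{H^{-1}}\le\ell^{20}h$.
\item $\norm{U(0)}_{H^2(B_2)}+\norm{U(T_1)}_{H^2(B_2^b)}=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing over the centers at distance at least $h/2$ from $x$, we have
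\begin{equation}\label{Sums}
\sum\Gamma(x-x_k)\le Ch^{-d},\qquad\sum|x-x_k|^{-d}\le C\ell h^{-d}.
\end{equation}
With \eqref{Scales}, this gives item 1 for the terms in $S_0$ and $S_1$.

In the $k$-th term of $U_g$, $E$ is convolved with a function of zero mean, supported in $Q_k$, of $L^1$ norm at most $Ch^d$. For $|x-x_k|\ge2h$, this term and its gradient are thus bounded by $Ch^{d+1}|x-x_k|^{1-d}$ and $Ch^{d+1}|x-x_k|^{-d}$. For the boundedly many other indices, they are bounded by $C\ell(h^2+h^d\eps^{2-d})$ and $Ch^dr^{1-d}$. Hence $U_g=o(1)$ and $|\nabla U_g|\le C\ell h^dr^{1-d}$. By \eqref{Scales}, the last bound is at most $C\beta/(\ell r)$ and at most $C\omega$. On each of the two lattices, the map $g\mapsto U_g$ commutes with $\partial_t\pm c\partial_2$, which gives the bound on $\partial_tU_g$.

The bounds in $L^6$, $L^1$ and $L^2$ follow by integrating over the $O(h^{-d})$ cubes. Next, $r^{-d}\le h^{-d}+\sum_k\psi(x-x_k)$, where $\psi=(\eps+|x|)^{-d}1_{|x|\le h}$ has integral $O(\ell)$. Splitting the convolution at distance $(\eps+|x|)/2$ from $x$ gives $\Gamma*\psi\le C\ell^2(\eps+|x|)^{1-d}$. We use this for the centers within $2h$ of $x$, and \eqref{Sums} for the others. We obtain $\Gamma*\omega\le C\ell^3\eps^{d-1}(r^{1-d}+h^{-d})$, as required. If $|f|\le\omega$, then $\norm f_{H^{-1}}\le C\norm{\Gamma*\omega}_{L^2}$, and $\norm{\eps/r}_{L^2}\le C\ell^{1/2}\eps/h$. This proves item 2.

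Item 3 follows from item 2 and interior regularity, as $\cL U(0)=0$ in $B_3$ and $\cL U(T_1)=0$ in $B_3^b$.
\end{proof}

\subsection{Estimates along the flow}

Given $w\in C([0,T_1]\times\T)\cap L^2(\mathrm{Lip})$, consider the flow of $v=w+U$. Let $K^0(t)$ and $K^1(t)$ be the sets transported by this flow with $K^0(0)=\overline{B_3}$ and $K^1(T_1)=\overline{B_3^b}$. We set
$$
K(t)=K^0(t)\cup K^1(t),\quad\mathcal K=\{(t,x):x\in K(t)\},\quad\Pi=\{|x_2|\le28L,\ |x_i|\le8L\text{ for }i\ne2\}.
$$

\begin{lemma}\label{Lem-Flow}
There is $\eta_0\in(0,1/60]$, depending only on $d,\lambda,\mu$, such that for $h$ small and all such $w$ with $|w|\le\eta_0c$:
\begin{enumerate}
\item $K^0(t)\subset\Pi$, $K^1(t)\subset\Pi+b$, the centers are at distance at least $\eps/2$ from $K(t)$, and $\T\setminus K(t)$ is connected;
\item along every trajectory in $K^0$ (upper sign) or in $K^1$ (lower sign),
$$
\int_0^{T_1}\big(\ell^{15}(\eps/r+h)\mp\div U\big)_+\,dt=o(1).
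$$
\end{enumerate}
\end{lemma}

\begin{proof}
Reversing time exchanges the roles of sources and sinks, so we consider $K^0$. Within distance $L$ of $\partial\Pi$ we have $T_1|v|\le L/2+o(1)$. Thus $K^0(t)\subset\Pi$, and $K^0(t)$ stays far from the sinks. Within distance $h/2$ of a source $x_k$, the variable $\xi=(x(t)-x_k(t))/\eps$ satisfies
\begin{equation}\label{ODE}
\big|(\eps/c)\dot\xi-(S_0(\xi)-e_2)\big|\le2\eta_0.
\end{equation}
On $|\xi|=1/2$, the radial component of $S_0-e_2$ is at least $1$. As $K^0(0)$ is far from the sources, $|\xi|\ge1/2$ at all times. The open set $\T\setminus K^0(T_1)$ is homeomorphic to $\T\setminus\overline{B_3}$, hence connected, and it contains the closed ball $K^1(T_1)$. Since $d\ge2$, removing this ball leaves it connected. Transport by the flow gives item 1.

For $|\xi|\ge1/2$ we have $S_0-e_2=\nabla\Upsilon$ with $|\Upsilon|\le C|\xi|$, and $e_2$ is the only critical point of $\Upsilon$. Fix a small closed ball $\mathcal N$ centered at $e_2$ on which $\div S_1\ge c_0>0$. The set $\mathcal N'=\{|\xi|\ge1/2:|\nabla\Upsilon|\le4\eta_0\}$ shrinks to $\{e_2\}$ as $\eta_0\to0$. Outside $\mathcal N'$, \eqref{ODE} gives
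$$
\frac d{dt}\Upsilon(\xi)\ge\frac c{2\eps}|\nabla\Upsilon|^2\ge\max\Big(\frac{8\eta_0^2c}\eps,\ \frac13|\nabla\Upsilon||\dot\xi|\Big).
$$
When the trajectory crosses the outer half of $\mathcal N$, $\Upsilon$ therefore increases by at least some $c_1>0$ independent of $\eta_0$. We fix $\eta_0$ so that the oscillation of $\Upsilon$ on $\mathcal N'$ is less than $c_1$.

Call \emph{passage} a maximal time interval on which $|x-x_k|<h/2$. During a passage, $\xi$ stays in $\mathcal N$ between its first and last visits to $\mathcal N'$, by the choice of $\eta_0$. The rest of the passage consists of at most two intervals, on which
$$
\int\frac{dt}r\le\frac C\eps\int\frac{dt}{1+|\Upsilon|}\le C\int\frac{d\Upsilon}{1+|\Upsilon|}\le C\ell.
$$
Since $|v|\le Cc$, at most $C/h$ passages reach $|x-x_k|\le h/4$. At all other times $r\ge h/4$. If $\mathcal T$ is the set of times at which $\xi\in\mathcal N$ for some source, we have proved that $\int_{[0,T_1]\setminus\mathcal T}dt/r\le C\ell/h$.

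Along the trajectory the terms in $S_0$ are divergence free, so $|\div U|\le C\ell\beta/r$. The contribution of $[0,T_1]\setminus\mathcal T$ to item 2 is thus at most $C(\ell^{16}\eps/h+\ell^{15}h+\ell^2\beta/h)=o(1)$. On $\mathcal T$, Lemma \ref{Lem-U} and \eqref{Sums} give
$$
\div U\ge\frac{c_0\beta}\eps-\frac{C\beta}{\ell\eps}-o(1)\ge\frac{c_0}{2h\ell^8},
$$
and the integrand vanishes.
\end{proof}

\subsection{The field $Z$}

\begin{lemma}\label{Lem-Runge}
Fix $h$ small. Let $\mathscr W$ be a compact subset of $C([0,T_1]\times\T)$, bounded in $L^2(\mathrm{Lip})$, whose elements satisfy $|w|\le\eta_0c$. There is a continuous map $(w,g)\mapsto Z$ from $\mathscr W\times\mathscr G$ to a finite dimensional space of smooth fields such that $Z$ vanishes near $\mathcal K$ and
$$
f_Z:=\theta_{50}(\cL Z-f_U)\quad\text{ satisfies }\quad\norm{f_Z}_{C^1([0,T_1];L^4)}<h.
$$
\end{lemma}

\begin{proof}
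Let $O\subset\T$ be a connected open set which is not contained in $\supp\theta_{50}$, and let $f\in C_c^\infty(O)$. We claim that $\theta_{50}f$ is a limit in $L^4$ of fields $\theta_{50}\cL Z$ with $Z\in C_c^\infty(O)$. Indeed, if $\psi\in L^{4/3}$ annihilates these fields, then $\cL(\theta_{50}\psi)=0$ in $O$. So $\theta_{50}\psi$ is analytic in $O$. It vanishes on an open subset of $O$, hence in all of $O$, and the Hahn-Banach theorem applies.

Fix $(w,g)$. By Lemma \ref{Lem-Flow}, every time has a neighborhood $I'$ for which there is such a set $O$ with $\supp f_U(t)\subset O$ and $\overline O\cap K(t)=\emptyset$ for all $t\in I'$. Using a partition of unity in time, we approximate $f_U$ in $C^1(L^4)$ by a finite sum of products $\chi(t)f(x)$, each with $\supp\chi\subset I'$ and $f\in C_c^\infty(O)$ for one of these pairs. The claim, applied to each $f$, gives a suitable $Z$.

By Gronwall's lemma, the flow depends continuously on $(w,g)\in\mathscr W\times\mathscr G$. The same $Z$ therefore works in a neighborhood of $(w,g)$. Both requirements are convex in $Z$, and we conclude by a finite partition of unity on $\mathscr W\times\mathscr G$.
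\end{proof}

\section{Linear estimates near vacuum}\label{Sec-Linear}

In this section $\rho$ and $u$ belong to $L^\infty(W^{1,4})\cap H^1(L^4)$, and $\min\rho>0$. If $z(0)\in H^2$ and $f\in L^\infty(L^4)\cap H^1(H^{-1})$, the equation $\rho D_uz+\cA z=f$ has a unique solution, and
\begin{equation}\label{Qual}
z\in L^\infty(H^2)\cap L^2(W^{2,4}),\qquad\partial_tz\in L^\infty(L^2)\cap L^2(H^1),\qquad\partial_t^2z\in L^2(H^{-1}).
\end{equation}
This is standard: one performs the energy estimate for $\partial_tz$ on a Galerkin approximation, and then uses elliptic regularity. The resulting bounds depend on the above norms and on $\min\rho$. Those of the next lemma do not.

\begin{lemma}\label{Lem-Linear}
Assume also that $\partial_t\rho+\div(\rho u)=0$, $\rho\le M$ and $\norm{\sqrt\rho u}_{L^\infty(L^6)}\le M$. Let $\rho\partial_tz+\cA z=f$. The following holds with $C=C(M)$.
\begin{enumerate}
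\item If $f=0$ and $\cA z(0)=\rho(0)G$, then $\norm{z-z(0)}_{L^\infty(H^\alpha)}\le CT_1^{1-\alpha/2}\norm G_{L^2}$.
\item If $z(0)=0$ and $f(0)=0$, then
$$
\norm z_{L^\infty(H^\alpha)}\le C\norm f_{L^2(H^{-1})}^{1-\alpha/2}\big(\norm f_{L^\infty(L^2)}+\norm{\partial_tf}_{L^2(H^{-1})}\big)^{\alpha/2}.
$$
\item If $z(0)=0$ and $f=\rho G$, with $\norm{\sqrt\rho G}_{L^\infty(L^2)}\le A_0$ and $\norm{\rho G}_{L^\infty(H^{-1})}\le A_1$, then
$$
\norm z_{L^\infty(H^\alpha)}\le C\min\big(T_1^{1-\alpha/2}A_0,\ A_0^{\alpha-1}A_1^{2-\alpha}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $\psi\in H^1$, the continuity equation gives
$$
\Big|\int\partial_t\rho\,|\psi|^2\Big|\le2M\norm{\sqrt\rho\psi}_{L^3}\norm{\nabla\psi}_{L^2}\le C\norm{\sqrt\rho\psi}_{L^2}^{1/2}\norm\psi_{H^1}^{3/2}.
$$
We test the equation with $z$, and its time derivative with $\partial_tz$. For $i=0,1$ we get
\begin{equation}\label{Energy}
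\frac d{dt}\norm{\sqrt\rho\,\partial_t^iz}_{L^2}^2+\frac1C\norm{\partial_t^iz}_{H^1}^2\le C\norm{\sqrt\rho\,\partial_t^iz}_{L^2}^2+C\norm{\partial_t^if}_{H^{-1}}^2.
\end{equation}
We also have $\norm z_{H^2}\le C\norm{\sqrt\rho\partial_tz}_{L^2}+C\norm f_{L^2}$. In item 1, $z-z(0)$ is thus bounded by $C\norm G_{L^2}$ in $H^2$ and by $C\sqrt{T_1}\norm G_{L^2}$ in $H^1$, and we interpolate. Item 2 follows in the same way from $\norm z_{L^\infty(H^1)}^2\le2\norm z_{L^2(H^1)}\norm{\partial_tz}_{L^2(H^1)}$.

Let $\mathcal E(t,t')$ be the evolution operator for $f=0$. In that case $\frac d{dt}\int\cA z\cdot z=-2\norm{\sqrt\rho\partial_tz}_{L^2}^2$. We use successively \eqref{Energy} for $i=0$, this identity with the weight $t-t'$, and \eqref{Energy} for $i=1$ with the weight $(t-t')^2$. After interpolation,
\begin{equation}\label{Smoothing}
\norm{\mathcal E(t,t')\psi}_{H^k}\le C(t-t')^{-k/2}\norm{\sqrt{\rho(t')}\psi}_{L^2},\qquad1\le k\le2.
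\end{equation}
Duhamel's formula gives the first bound of item 3.

Let $\widetilde{\mathcal E}$ be the evolution operator of $\rho D_uz+\cA z=0$. We have $\norm{\sqrt\rho u\cdot\nabla z}_{L^2}\le C\norm z_{H^\alpha}$. By Duhamel's formula and the singular Gronwall lemma, $\widetilde{\mathcal E}$ satisfies \eqref{Smoothing} for $k=\alpha$, and then for $k=1$. For the pairing $\int\rho z\cdot z'$, the adjoint equation is $-\rho D_uz'+\cA z'=0$, which has the same form after time reversal. The case $k=1$ thus gives, by duality,
$$
\norm{\sqrt{\rho(t)}\,\widetilde{\mathcal E}(t,t')\psi}_{L^2}\le C(t-t')^{-1/2}\norm{\rho(t')\psi}_{H^{-1}}.
$$
We compose this with the case $k=\alpha$. The solution of $\rho D_uz_1+\cA z_1=\rho G$, $z_1(0)=0$, then satisfies
$$
\norm{z_1}_{L^\infty(H^\alpha)}\le C\int_0^\infty\min\big(A_0t^{-\alpha/2},A_1t^{-(\alpha+1)/2}\big)dt\le CA_0^{\alpha-1}A_1^{2-\alpha}.
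$$
Finally, the first bound applies to $z-z_1$, with $u\cdot\nabla z_1$ in place of $G$.
\end{proof}

\section{Proof of Theorem \ref{Thm-Main}}\label{Sec-Proof}

\subsection{Definition of the fixed point map}

\subsubsection{Reference state and parameters}

For $\mathbf y\in\mathscr Y$, with $(\rho_1,u_1)$ given by Proposition \ref{Prop-Final}, set
\begin{gather*}
\varrho^0=\theta_2\rho_0,\qquad\varrho^1=(\theta_2\rho_1)^b,\qquad\varrho=\varrho^0+\varrho^1,\qquad W_*=-\cA^{-1}\nabla p(\varrho),\\
W=W_*+\theta_1\big(u_0-U(0)-W_*\big)+\theta_1^b\big(u_1^b-U(T_1)-W_*\big).
\end{gather*}
The field $W-W_*$ is supported in $B_2\cup B_2^b$, where $\varrho$ is bounded from below. We can thus write
$$
\cA W+\nabla p(\varrho)=\cA(W-W_*)=\varrho G_0,\qquad\supp G_0\subset B_2\cup B_2^b.
$$
Once the quantity in item 3 of Lemma \ref{Lem-U} is less than $1$, the norms $\norm\varrho_{H^2}$, $\norm W_{H^2}$ and $\norm{G_0}_{L^2}$ are bounded in terms of the data of the theorem only. We fix accordingly
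$$
M_0\ge1+\norm W_{W^{1,q}}+\norm\varrho_{L^4}+\norm\varrho_{L^\infty}.
$$
Let $M_\Psi$ be a bound of $\norm{\Delta^{-1}\div(\rho w)}_{L^\infty}$ for $\norm\rho_{L^4}\le M_0$ and $\norm w_{W^{1,q}}\le M_0$. We set
$$
M_1=M_0\exp(2M_\Psi/\nu+2).
$$
The density constructed on $[0,T_1]$ will be less than $M_1$. On this time interval we may therefore modify $p$ above $M_1$, so that it is constant for large densities.

The other parameters are chosen in the order
$$
T_1\text{ small},\qquad\iota\text{ small},\qquad h\text{ small},\qquad R\text{ large},\qquad\delta\text{ small}.
$$
Below, $C$ is independent of these five parameters. The constant $C'$ may depend on $T_1$ and $\iota$, the constant $C_h$ also on $h$, and $C_R$ also on $R$. None of them depends on $\delta$. We write $\so$ for a quantity which can be made arbitrarily small by choosing $T_1$, then $\iota$, then $h$, and then, for any given $R$, choosing $\delta$. From the start we require that $4T_1\sup_{\rho>0}\rho|p'(\rho)|\le\nu$, and that $\norm w_{W^{1,q}}\le M_0$ imply $|w|\le\eta_0c$.

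Let $\mathcal M$ be a mollification in $(t,x)$ at scale $\iota<T_1/3$, and let $\Theta=\theta_4+\theta_4^b$. We take for $\mathscr G$ the closure in $C^4$ of the convex set $\{\ddot a\,\Theta\mathcal Mf:\ \norm f_{L^\infty}\le M_1\}$. The unknown $(\mathbf y,g,w,F)$ lies in
$$
\mathscr C=\mathscr Y\times\mathscr G\times\mathcal X,\qquad\mathcal X=\big(C(W^{1,4})\cap L^2(C^1)\cap H^1(L^4)\big)\times L^2(W^{1,4}).
$$
Here $F$ stands for the effective viscous flux. Treating it as a separate unknown makes the map compact. With a homotopy parameter $\varkappa$, let $\mathscr D\subset[0,1]\times\mathscr C$ be defined by
\begin{equation}\label{Def-D}
\norm w_{C(W^{1,q})}\le M_0,\qquad\norm{(w,F)}_{\mathcal X}\le R.
\end{equation}
Lemma \ref{Lem-Runge} applies to the uniform closure $\mathscr W$ of the set of these fields $w$. To each point of $\mathscr D$ we thus associate
$$
U,\qquad Z,\qquad v=w+U,\qquad u=v+Z.
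$$

\subsubsection{The density}

Let $X(t,x)$ be the flow of $u$ starting at time $0$. For $x$ near $K(0)$ it coincides with the flow of $v$. Let $\phi=(1-\theta_2)(1-\theta_2^b\circ X(T_1))$. We define $\rho$ and $J$ by
\begin{equation}\label{Def-rho}
\left\{\begin{aligned}
&\rho(t,X(t,x))=e^{-J(t,x)}\big[\varrho^0(x)+e^{J(T_1,x)}\varrho^1(X(T_1,x))+\delta\phi(x)\big],\\
&J=J_0+\frac\varkappa\nu\int_0^tp(\rho)\circ X\,dt',\qquad J_0=\int_0^t\Big(\div(U+Z)+\frac F\nu\Big)\circ X\,dt'.
\end{aligned}\right.
\end{equation}
For each $x$, this is a fixed point problem for $J(\cdot,x)$ in $C([0,T_1])$. Since $\log\rho$ is a $2$-Lipschitz function of $J$, it is a contraction of ratio $1/2$. So $\rho$ is well defined, and depends continuously, in the uniform norm, on the point of $\mathscr D$. Taking difference quotients, we obtain for almost every $x$
\begin{equation}\label{Grad-J}
\sup_t|\nabla J|\le2\sup_t|\nabla J_0|+Ce^{2\sup_t|J|}\big(|\nabla\varrho^0|+|\nabla(\varrho^1\circ X(T_1))|+\delta|\nabla\phi|\big).
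\end{equation}
Write $\rho=\rho^0+\rho^1+\rho^\delta$ according to the three terms in \eqref{Def-rho}. Then $\rho^i(t)$ is supported in $K^i(t)$ for $i=0,1$, and
\begin{equation}\label{Background}
\norm\rho_{L^\infty(W^{1,4})\cap H^1(L^4)}\le C_R,\qquad\rho\ge\delta/C_R,\qquad\norm{\rho^\delta}_{L^\infty(W^{1,4})}\le C_R\delta.
\end{equation}
We shall often use that \emph{$\rho=\rho^\delta$ on the support of $Z$, while the derivatives of $Z$ are bounded by $C_R$}. Note also that
\begin{equation}\label{Ends}
\rho(0)=\varrho=\rho_0\ \text{ in }B_2,\qquad\rho(T_1)=\varrho=\rho_1^b\ \text{ in }B_2^b.
\end{equation}

\subsubsection{The velocity}

The initial velocity has to be compatible with the near vacuum. We set $w_{\rm in}=W+(1-\theta_1)V$, where
$$
V=\cA^{-1}\big[(\rho(0)-\varrho)G_0-\nabla\big(p(\rho(0))-p(\varrho)\big)+f_Z(0)\big].
$$
We have $\cA V=0$ in $B_2$, so that $\norm{\theta_1V}_{H^2}\le C\norm V_{H^1}$. Consequently
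\begin{equation}\label{Compat}
\cA w_{\rm in}+\nabla p(\rho(0))-f_Z(0)=\rho(0)G_0-\cA(\theta_1V)=:\rho(0)G_1,
\end{equation}
with $\norm{G_1}_{L^2}\le C$ whenever $\rho\le M_1$. Let $f_a=\ddot a(\rho-\Theta\mathcal M\rho)$, and let $w'$ solve
\begin{equation}\label{Eq-w}
\rho D_uw'+\cA w'+\varkappa\nabla p(\rho)=\varkappa\big(f_a+f_Z-\rho D_u(U+Z)\big),\qquad w'(0)=\varkappa w_{\rm in}.
\end{equation}
We set $y_0=\theta_1\,(w'(T_1)-W)(\cdot+b)$, and let $\hat y_0$ be its radial projection on the ball of radius $\eta^2$ of $H^\alpha$.

Let $\mathscr O$ be the set where both inequalities in \eqref{Def-D} are strict and $\max\rho<M_1$. It is relatively open in $[0,1]\times\mathscr C$. We define $\mathscr F:\overline{\mathscr O}\to\mathscr C$ by
$$
\mathscr F(\varkappa,\mathbf y,g,w,F)=\big(\varkappa\mathscr H(\mathbf y,\hat y_0),\ \varkappa\ddot a\,\Theta\mathcal M\rho,\ w',\ F'\big),\qquad F'=\nu\div w'-\varkappa p(\rho).
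$$

\begin{lemma}\label{Lem-Compact}
The map $\mathscr F$ is continuous and has relatively compact range.
\end{lemma}

\begin{proof}
Here all the parameters are fixed. By \eqref{Background}, $w'$ is bounded in the spaces \eqref{Qual}. By the Aubin-Lions lemma, it stays in a compact subset of $C(H^\alpha\cap W^{1,4})\cap L^2(C^1)\cap H^1(L^4)$. The field $\tilde w=w'-\frac\varkappa\nu\nabla\Delta^{-1}p(\rho)$ satisfies
\begin{equation}\label{Eff}
-\cL\tilde w=\varkappa(f_a+f_Z)-\zeta w'-\rho D_u\big(w'+\varkappa(U+Z)\big),\qquad F'=\nu\div\tilde w-\varkappa\langle p(\rho)\rangle.
\end{equation}
Since $\rho$ and $u$ stay in compact sets for the uniform norm, $\cL\tilde w$ stays in a compact subset of $L^2(L^4)$. So $F'$ stays in a compact subset of $L^2(W^{1,4})$. Along a convergent sequence of arguments, $\rho$ and $u$ converge uniformly and $w_{\rm in}$ converges weakly in $H^2$. Continuity follows from compactness and from uniqueness for \eqref{Eq-w}.
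\end{proof}

\subsection{Estimates on the fixed points}

\begin{proposition}\label{Prop-Apriori}
The parameters can be chosen so that every fixed point of $\mathscr F(\varkappa,\cdot)$ in $\overline{\mathscr O}$ lies in $\mathscr O$, and satisfies $\norm{y_0}_{H^\alpha}\le\eta^2$ if $\varkappa=1$.
\end{proposition}

\begin{proof}
At a fixed point, $\partial_tJ=(\div u)\circ X$. So $e^J$ is the Jacobian of $X$, and $\rho^0,\rho^1,\rho^\delta$ solve the continuity equation with velocity $u$. For the first two, $u$ may be replaced by $v$. We have $\rho\le M_1$. By Lemma \ref{Lem-U} and \eqref{Background},
$$
\norm{\sqrt\rho u}_{L^\infty(L^6)}+\norm v_{L^\infty(L^6)}+\norm{\nabla v}_{L^\infty(L^1)}\le C.
$$
In particular Lemma \ref{Lem-Linear} applies, with a constant independent of the five parameters.

\medskip
\noindent\emph{Step 1. The lumps hardly move.} For $i=0,1$, the function $\rho^i-\varrho^i$ solves the continuity equation with source $-\div(\varrho^iv)$, which is bounded in $L^\infty(L^1)$. It vanishes at one end of the time interval. Hence $\norm{\rho-\varrho}_{L^\infty(L^1)}\le CT_1+C_R\delta$, and
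\begin{equation}\label{Close}
\norm{\rho-\varrho}_{L^\infty(L^4)}=\so.
\end{equation}
A trajectory in $K^0$ which leaves $B_4$, or a trajectory in $K^1$ which leaves $B_4^b$, satisfies $\int|U|\,dt\ge L/2$. The mass carried by such trajectories is at most $\frac2L\iint\rho|U|$, which tends to $0$ with $h$. Thus $(1-\Theta)\rho$ tends to $0$ in $L^\infty(L^2)$ with $h$ and $\delta$. Moreover $\norm{\rho-\mathcal M\rho}_{H^{-1}}\le C\iota$ on the support of $\ddot a$, since $\partial_t\rho$ and $\nabla\rho$ are bounded in $L^\infty(H^{-1})$.

For fixed $T_1$, the force $f_a$ is therefore bounded in $L^\infty(L^\infty)\cap W^{1,\infty}(H^{-1})$, and tends to $0$ in $L^\infty(H^{-1})$ with $\iota$, $h$ and $\delta$. By interpolation, $\norm{\Delta^{-1}\div f_a}_{L^\infty(L^\infty)}=\so$.

\medskip
\noindent\emph{Step 2. The bound $M_0$.} The field $z=w+\varkappa\cA^{-1}(\nabla p(\rho)-f_Z)$ solves
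$$
\rho\partial_tz+\cA z=\varkappa f_a+\rho G_2-\varkappa\rho D_vU,\qquad\cA z(0)=\varkappa\rho(0)G_1,
$$
with
$$
G_2=-u\cdot\nabla w+\varkappa\cA^{-1}\partial_t(\nabla p(\rho)-f_Z)-\varkappa(Z\cdot\nabla U+D_uZ).
$$
We have $\partial_tp(\rho)=-\div(pu)+(p-\rho p')\div u$ and $|p|+|\rho p'|\le C\rho$. By Lemma \ref{Lem-U}, $\norm{\partial_tp(\rho)}_{L^\infty(H^{-1})}\le C$. Hence $\norm{\sqrt\rho G_2}_{L^\infty(L^2)}\le C$.

We estimate $z-z(0)$ in $L^\infty(H^\alpha)$ by superposition, using Lemma \ref{Lem-Linear}. The initial datum and $G_2$ contribute at most $CT_1^{1-\alpha/2}$. The force $f_a$ contributes $\so$, by item 2 of that lemma and Step 1. Since $|D_vU|\le C'\omega$, the last term contributes at most
$$
C'\big(\ell^4h^{-1/(d-1)}\big)^{\alpha-1}\big(\ell^{20}h\big)^{2-\alpha}\le C'\ell^{20}h^{1/10}.
$$
Indeed, the exponent of $h$ is $1/5$ for $d=2$ and $1/10$ for $d=3$. Next,
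$$
z(0)-\varkappa(W-W_*)=\varkappa\cA^{-1}\big((\rho(0)-\varrho)G_0\big)-\varkappa\theta_1V
$$
is bounded in $H^2$, and is $\so$ in $H^1$ by \eqref{Close} and the embedding $L^{4/3}\subset H^{-1}$. Altogether,
\begin{equation}\label{w-W}
\norm{w-\varkappa W+\varkappa\cA^{-1}\nabla(p(\rho)-p(\varrho))}_{L^\infty(H^\alpha)}=\so.
\end{equation}
By \eqref{Close}, the pressure term is $\so$ in $L^\infty(W^{1,q})$. This gives $\norm w_{C(W^{1,q})}<M_0$. At time $T_1$ this term is annihilated by $\cL$ in $B_2^b$, by \eqref{Ends}. Its product with $\theta_1^b$ is thus $\so$ in $H^2$. For $\varkappa=1$ we get $\norm{y_0}_{H^\alpha}=\so\le\eta^2$.

\medskip
\noindent\emph{Step 3. The bound $M_1$.} Let $\Psi=\Delta^{-1}\div(\rho w)$. By \eqref{Close}, $|\Psi|\le M_\Psi$. Applying $\Delta^{-1}\div$ to \eqref{Eq-w}, we get
$$
\nu\div w-D_u\Psi=-\mathcal Q+\varkappa(p-\langle p\rangle)+\Delta^{-1}\div\big(\zeta w-\varkappa(f_a+f_Z)+\varkappa\rho D_u(U+Z)\big),
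$$
where $\mathcal Q=\sum_{i,j}[u_j,\partial_i\partial_j\Delta^{-1}](\rho w_i)$. The kernel of this commutator gives
$$
|\mathcal Q(x)|\le C\int_\T\frac{|u(x)-u(x')|}{|x-x'|^d}\rho(x')\,dx'.
$$
Let $x\in K(t)$. The contribution of $w$ to this integral is at most $C$, by H\"older continuity. That of $Z$ is at most $C_R\delta$, because $Z(x)=0$. For $U$, we integrate $\nabla U$ along rays from $x$ and use polar coordinates, which gives the bound $C\,\Gamma*|\nabla U|$. Finally, the kernel of $\Delta^{-1}\div$ is bounded by $C\Gamma$. So, on $\mathcal K$,
$$
|\nu\div w-D_u\Psi|\le C+C'\,\Gamma*\omega\le C+\nu\ell^{15}(\eps/r+h).
$$
We integrate $D_u\log\rho=-\div w-\div U$ along a trajectory, forward from $0$ in $K^0$ and backward from $T_1$ in $K^1$. At the starting point $\rho\le M_0$. Lemma \ref{Lem-Flow} yields
$$
\rho\le M_0\exp(2M_\Psi/\nu+CT_1+\so)<M_1\quad\text{ on }\mathcal K.
$$
Outside $\mathcal K$ we have $\rho\le C_R\delta$. Thus $\max\rho<M_1$.

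\medskip
\noindent\emph{Step 4. The material derivative.} To avoid any dependence on $Z$, we differentiate along $v$. Let $\dot w=D_vw$, and write \eqref{Eq-w} as
$$
\rho(\dot w+\varkappa D_vU+H)+\cA w+\varkappa\nabla p=\varkappa(f_a+f_Z),\qquad H=Z\cdot\nabla w+\varkappa(Z\cdot\nabla U+D_uZ).
$$
We apply $D^*=\partial_t+\div(v\,\cdot)$ and test with $\dot w$. This is legitimate because $\dot w\in L^2(H^1)\cap H^1(H^{-1})$, by \eqref{Qual}. We use the identities
$$
D^*(\rho\psi)=\rho D_v\psi-\div(\rho Z)\psi,\qquad D^*\partial_i\psi=\partial_i(D_v\psi+\psi\div v)-\div(\psi\,\partial_iv).
$$
Together with $D_vp=-p'(\rho)(\rho\div v+\div(\rho Z))$, they give
\begin{gather*}
\norm{D^*\cA w-\cA\dot w}_{H^{-1}}\le C_h(1+\norm{\nabla w}_{L^4}^2),\qquad\norm{D^*(\nabla p-f_a-f_Z)}_{H^{-1}}\le C_h+C_R\delta,\\
\norm{D^*(\rho D_vU)}_{L^2}\le C_h(1+\norm{\sqrt\rho\dot w}_{L^2})+C_R\delta,\qquad\norm{D^*(\rho H)}_{L^2}\le C_R\delta(1+\norm{\dot w}_{H^1}),\\
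\int D^*(\rho\dot w)\cdot\dot w\ge\frac12\frac d{dt}\norm{\sqrt\rho\dot w}_{L^2}^2-C_R\delta\norm{\dot w}_{H^1}^2.
\end{gather*}
For the terms containing $Z$, we used $\norm{\nabla w}_{L^4}\le R$ and \eqref{Background}, which implies $\norm{\div(\rho Z)}_{L^4}\le C_R\delta$. For $\delta$ small we obtain
$$
\frac d{dt}\norm{\sqrt\rho\dot w}_{L^2}^2+\frac1C\norm{\dot w}_{H^1}^2\le C_h\big(1+\norm{\sqrt\rho\dot w}_{L^2}^2+\norm{\nabla w}_{L^4}^4\big).
$$
By \eqref{Eff}, $\norm{\nabla w}_{L^6}\le C_h(1+\norm{\sqrt\rho\dot w}_{L^2})$. By interpolation, $\norm{\nabla w}_{L^4}^4\le M_0^{5/2}\norm{\nabla w}_{L^6}^{3/2}$. By \eqref{Compat}, $\norm{\sqrt\rho\dot w(0)}_{L^2}\le C_h$. Gronwall's lemma and \eqref{Eff} now give
\begin{equation}\label{Hoff}
\norm{\dot w}_{L^2(H^1)}+\norm w_{L^\infty(W^{1,6})}+\norm{\partial_tw}_{L^2(L^4)}+\norm{\tilde w}_{L^2(W^{2,4})}+\norm F_{L^2(W^{1,4})}\le C_h.
\end{equation}

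\medskip
\noindent\emph{Step 5. The bound $R$.} Let $\Sigma=\norm{\nabla v}_{L^1(L^\infty)}$. For $x\in K(0)$ we have $|J|\le C\Sigma$ and $|\nabla X|+|(\nabla X)^{-1}|\le Ce^{C\Sigma}$, and $Z$ does not contribute to $J_0$. We use \eqref{Grad-J} and \eqref{Hoff} on $\mathcal K$, and \eqref{Background} outside. This gives $\norm{\nabla\rho}_{L^\infty(L^4)}\le C_he^{C\Sigma}$. The classical inequality
$$
\norm{\nabla^2\Delta^{-1}f}_{L^\infty}\le C(1+\norm f_{L^\infty})\log(e+\norm{\nabla f}_{L^4}),
$$
applied to $f=p(\rho)$, then yields
$$
\norm{\nabla w(t)}_{L^\infty}\le C\norm{\tilde w(t)}_{W^{2,4}}+C_h+C\Sigma.
$$
Integrating in time, $\Sigma\le C_h+CT_1\Sigma$. The last constant $C$ is independent of the parameters, so we may require $CT_1\le1/2$. Then $\Sigma\le C_h$ and $\norm w_{L^2(C^1)}\le C_h$. With \eqref{Hoff} we get $\norm{(w,F)}_{\mathcal X}\le C_h$. We choose $R$ larger than this constant. This determines the map $Z$, and we finally choose $\delta$.
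\end{proof}

\subsection{The fixed point argument}

We use the following form of the Leray-Schauder theorem, which is a consequence of the homotopy invariance of the fixed point index \cite[Section 11]{Amann}. Let $\mathscr C\ni0$ be a closed convex subset of a Banach space, and let $\mathscr O$ be a relatively open subset of $[0,1]\times\mathscr C$ containing $(0,0)$. Let $\mathscr F:\overline{\mathscr O}\to\mathscr C$ be continuous with relatively compact range, with $\mathscr F(0,\cdot)=0$ and with no fixed point on $\overline{\mathscr O}\setminus\mathscr O$. Then $\mathscr F(1,\cdot)$ has a fixed point.

It only remains to check that $(0,0)\in\mathscr O$. At this point $\partial_tJ=(\div U)\circ X$ for $x\in K(0)$. Lemma \ref{Lem-Flow} and \eqref{Background} thus give $\rho\le eM_0<M_1$. By Lemma \ref{Lem-Compact} and Proposition \ref{Prop-Apriori}, there is a fixed point with $\varkappa=1$.

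For this fixed point the continuity equation holds, and $f_a+g=\rho\ddot a$. In $B_{50}$, \eqref{Eq-w} and \eqref{Eq-U} give
$$
\rho D_uu-\cL u+\nabla p(\rho)=f_a+f_Z+g+f_U-\cL Z=\rho\ddot a.
$$
So $(\rho,u)$ solves \eqref{NS-moving}, and $\min\rho>0$ by \eqref{Background}.

We turn to the regularity. Since $u\in L^2(W^{2,4})$, the flow and its inverse belong to $C(W^{2,4})$, and composition with them acts continuously on $H^2$. By \eqref{Qual} and \eqref{Eff}, $\tilde w\in L^2(H^3)$ and $F\in L^2(H^2)$. Hence $J_0\in H^1(H^2)$. We differentiate \eqref{Def-rho} once more, using that $p$ is smooth on the range of $\rho$. The terms containing $\nabla^2J$ are absorbed as in \eqref{Grad-J}. The other terms are second derivatives of $H^2$ functions or products of two $L^4$ functions. Thus $J\in H^1(H^2)$ and $\rho\in C(H^2)$. It follows that $w=\tilde w+\nu^{-1}\nabla\Delta^{-1}p(\rho)$ belongs to $L^2(H^3)\cap H^1(H^1)\subset C(H^2)$. So does $u$, as $U$ and $Z$ are smooth.

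Therefore \eqref{Frame} is a strong solution of \eqref{NS} on $[0,T_1]\times\Omega$. Recall that $Z=0$ on $\mathcal K$. By \eqref{Ends} and the definitions of $W$, $w_{\rm in}$ and $y_0$, this solution goes from $(\rho_0,u_0)$ to $(\rho_1,u_1+y_0)$. We have $y_0\in H^2$, and $\hat y_0=y_0$ by Proposition \ref{Prop-Apriori}. Thus $\mathbf y=\mathscr H(\mathbf y,y_0)$, and Proposition \ref{Prop-Final} continues the solution up to $(\overline\rho,\overline u)(T)$. This proves Theorem \ref{Thm-Main}.\qed

\section{Further comments}\label{Sec-Further}

\noindent{\bf Necessity of replacing the fluid.} Although the flow of the target need not flush the domain, the flow of the controlled solution has to do so in general.

\begin{proposition}\label{Prop-Neg}
Let $(\rho,u)$ be a strong solution of \eqref{NS}, and let $x(t)$ be a trajectory of $u$ which stays in $\Omega$ for $t\in[0,T]$. If $\rho(T)$ is Lipschitz near $x(T)$, then $\rho(0)$ is Lipschitz near $x(0)$.
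\end{proposition}

\begin{proof}
Extend $u$ to $\T$, and take $\chi\in C_c^\infty(\Omega)$ equal to $1$ on an open neighborhood $O$ of the trajectory. Set $m=\chi\rho u$, $\Psi=\Delta^{-1}\div m$ and $\mathcal Q=\sum_{i,j}[u_j,\partial_i\partial_j\Delta^{-1}]m_i$. Then $\Psi\in L^\infty(H^3)\subset L^\infty(\mathrm{Lip})$. The kernel bound used in Step 3 gives
$$
\norm{\nabla\mathcal Q}_{L^\infty}\le C\norm{\nabla u}_{C^{0,1/4}}\norm m_{W^{1,4}}\in L^2(0,T).
$$
By the momentum equation, $H=D_u\Psi-\mathcal Q-\nu\div u+p(\rho)$ belongs to $L^2((0,T)\times O)$ and is harmonic in $O$. The function $\Xi=\nu\log\rho+\Psi$ solves
$$
D_u\Xi=H+\mathcal Q-p\big(e^{(\Xi-\Psi)/\nu}\big).
$$
The flow is bi-Lipschitz. We conclude by applying Gronwall's lemma, backward in time, to the difference of the values of $\Xi$ on two nearby trajectories.
\end{proof}

\noindent{\bf No-slip walls.} Suppose that $u=0$ is imposed on a nonempty open part of $\partial\Omega$. The particles starting close enough to a point of this part then stay in $\Omega$ up to time $T$. Since $d\ge2$, Baire's theorem provides arbitrarily small functions in $H^2(\Omega)$ which are Lipschitz on no ball. Take for $\rho_0$ a positive constant plus such a function, and $u_0=0$. By Proposition \ref{Prop-Neg}, no smooth state can be reached, whatever $T$ is. So even the local version of Theorem \ref{Thm-Main} fails in the presence of a wall, in contrast with the incompressible case \cite{LLWZ}.

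\smallskip
\noindent{\bf Open questions.} Our solution has very small densities and very large velocities at intermediate times, and we obtain no useful bound on the controls. We do not know whether the global result holds when a lower bound on the density is prescribed. The proof also requires that the viscosities do not vanish with the density, and that $d\ge2$. Finally, we do not treat controls acting only on the inflow boundary, the second problem of \cite[Section 6]{EGG}.

\appendix
\section{Computations for the Carleman estimate}\label{App}

We recall the classical proof of \eqref{Carleman}, in order to track the parameter $\Lambda$. Let $\psi=e^{-\varphi}z$. Since $\nabla\varphi=-\tau e_1$ and $\nabla\tau=\Lambda\tau e_1$, we have $e^{-\varphi}(\mathfrak b\partial_t+\Delta)z=P_1\psi+P_2\psi+\Lambda\tau\psi$, where
$$
P_1\psi=\Delta\psi+\tau^2\psi+\mathfrak b\,\partial_t\varphi\,\psi,\qquad P_2\psi=\mathfrak b\partial_t\psi-2\tau\partial_1\psi-2\Lambda\tau\psi.
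$$
Integrating by parts,
$$
\iint(\Delta\psi+\tau^2\psi)(-2\tau\partial_1\psi-2\Lambda\tau\psi)=\Lambda\iint\big(\tau|\nabla\psi|^2+2\tau|\partial_1\psi|^2+\tau^3\psi^2-\Lambda^2\tau\psi^2\big).
$$
Expressing $\partial_t\psi$ in terms of $P_2\psi$, we also get
$$
\iint\mathfrak b\,\Delta\psi\,\partial_t\psi=\iint\Big(\frac12\partial_t\mathfrak b|\nabla\psi|^2-\nabla\mathfrak b\cdot\nabla\psi\,\partial_t\psi\Big)\ge-\frac14\norm{P_2\psi}_{L^2}^2-C\iint\big(\tau|\nabla\psi|^2+\Lambda^2\tau\psi^2\big).
$$
We have $\tau^2+\tau|\partial_t\tau|+\tau|\partial_t\varphi|+|\partial_t^2\varphi|\le C(\Lambda)s^{-1}\tau^3$. After one integration by parts, the other terms of $\iint P_1\psi\,P_2\psi$ are thus bounded by $C(\Lambda)s^{-1}\iint\tau^3\psi^2$, and so is $\norm{\Lambda\tau\psi}_{L^2}^2$. For $\Lambda$ large and $s\ge s_0(\Lambda)$ we obtain
$$
\Lambda\iint e^{-2\varphi}\big(\tau^3|z|^2+\tau|\nabla z|^2\big)\le C\iint e^{-2\varphi}|\mathfrak b\partial_tz+\Delta z|^2.
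$$
We apply this to $\tau^{-m-3/2}z$. The additional terms, including the one in $\partial_t\mathfrak b$, are bounded pointwise by $C(\Lambda)\tau^{-m-3/2}(|\nabla z|+\tau|z|)$. They are absorbed for $s$ large, which gives \eqref{Carleman}.

\end{document}
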